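# Eisenstein classes of torus bundles and Gross–Stark units

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Roset and Xu that the special values of their log-rigid Eisenstein class for $\mathrm{SL}_n(\mathbb Z)$ are $p$-adic logarithms of Gross–Stark units, and we extend it to non-maximal orders. We also prove the conjecture of Dasgupta and Spieß on the principal minors of Gross's regulator matrix, for every character that does not factor through the $p$-cyclotomic extension. The geometric input is an integral version of de Mello Bezerra's comparison of the topological polylogarithm with Shintani cones.

## 1. Results

Throughout, $F$ is totally real of degree $n\ge2$, and $V=F\otimes\mathbb R=\mathbb R^n$. A subscript $+$ means totally positive. Let $E$ be the group of totally positive units. An orientation of $E\otimes\mathbb R$ gives a fundamental class $[E']$ for each subgroup $E'$ of finite index.

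Fix a prime $p$ and embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\mathbb C_p$, and put $\log_pp=0$. Let $K/\mathbb Q_p$ be a sufficiently large finite extension, with ring of integers $A$.

Groups act on functions by $(\gamma f)(x)=f(\gamma^{-1}x)$, and $\mathrm{sgn}$ is the sign of the determinant. If a cohomology class $\kappa$ takes values in linear forms and a subgroup fixes $f$, then $\kappa(f)$ denotes the resulting class of that subgroup.

### 1.1 The conjecture of Roset and Xu

Let $p$ be inert in $F$, and let $c>1$ be prime to $p$. Let $L\subset F$ be a lattice that agrees with $O_F$ at the primes dividing $cp$, and put $T=V/L$. The Eisenstein class of Sullivan and Bergeron–Charollois–García [BCG] is the unique class
$$z\in H^{n-1}_{\mathrm{SL}(L)}(T\setminus T[c],A)$$
that has residue $T[c]-c^n\{0\}$ and is fixed by $[a]_*$ for all positive $a$ prime to $c$.

Let $\mathbb D$ be the module of $A$-valued measures on $\mathbb X=L_p\setminus pL_p=O_p^\times$, and let $\mathbb D_0$ be the submodule of total mass zero. By Shapiro's lemma and passage to the limit, the conditions
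$$\mu_L(1_{x+p^kO_p})=(x/p^k)^*z\qquad(x\in L\setminus pL,\ k\ge1)$$
determine a class $\mu_L\in H^{n-1}(\mathrm{SL}(L),\mathbb D)$. It has a unique lift
$$\mu_{0,L}\in H^{n-1}(\mathrm{GL}(L),\mathbb D_0(\mathrm{sgn}))\otimes\mathbb Q .$$
This is the class $\mu_0$ of [RX]. That paper takes $p$ large; §2 establishes existence and uniqueness for every $p$.

Let $\mathcal O$ be the multiplier ring of $L$, and put $E_L=E\cap\mathcal O$. The function $\log_p$ on $\mathbb X$ is $E_L$-invariant modulo constants, so we may set
$$J(L)=\langle\mu_{0,L}(\log_p),[E_L]\rangle .$$
If $\tau$ is an oriented basis of $L$, this is the value $J_{E,\mathcal L}[\tau]$ of the log-rigid class of [RX] at the point $\tau$ of Drinfeld's symmetric domain.

Let $H_{\mathcal O}$ be the narrow ring class field of $\mathcal O$. The prime $pO_F$ splits completely in it, so $H_{\mathcal O}\subset F_p$. Put $\zeta(L,s)=\sum_{x\in L_+/E_L}\mathrm Nx^{-s}$. The functional equation gives $\zeta(\alpha L,0)=\mathrm{sign}(\mathrm N\alpha)\zeta(L,0)$. Hence there is a unique $u_L\in O_{H_{\mathcal O}}[1/p]^\times\otimes\mathbb Q$, inverted by every complex conjugation, with
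$$\mathrm{ord}_p(\sigma_{\mathfrak a}u_L)=(1-c^n)\,\zeta(\mathfrak a^{-1}L,0)$$
for all invertible $\mathcal O$-ideals $\mathfrak a$. For $L=O_F$ this is the Gross–Stark unit.

**Theorem A.** *For every invertible $\mathcal O$-ideal $\mathfrak a$ prime to $cp$,*
$$J(\mathfrak a^{-1}L)=\pm\log_p(\sigma_{\mathfrak a}u_L),$$
*with a sign that depends only on $n$ and the orientation conventions. Conjecture 1.6 of [RX], which is the case $L=O_F$ with their normalization, is true.*

The conjecture was known in three forms:

- for $n=2$, by Darmon–Pozzi–Vonk [DPV];
- after taking the trace to $\mathbb Q_p$ [RX, Theorem 1.5];
- for $F/\mathbb Q$ Galois and $\mathfrak a$ Galois-stable [RX, Theorem 1.7].

Non-maximal orders are raised as a further question in [RX, Remark 1.8]. For odd $n$ both sides vanish.

### 1.2 The conjecture of Dasgupta and Spieß

Now let $p$ be arbitrary. Let $\chi$ be a totally odd character of finite order, cutting out $H/F$. Let $R=\{\mathfrak p_1,\dots,\mathfrak p_r\}$, with $r\ge1$, be the set of primes above $p$ that split completely in $H$. Write $F_i,O_i,o_i$ for the completion at $\mathfrak p_i$, its ring of integers and its valuation. Put $F_R=\prod F_i$, and fix embeddings $H\subset F_i$ over $F$.

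Let $u_i$ span the $\chi^{-1}$-part of $O_H[1/\mathfrak p_i]^\times\otimes K$. For a tuple $g=(g_i)$ of continuous homomorphisms $g_i:F_i^\times\to K$, put
$$\mathcal R_\chi(g)=\det\big(g_j(u_i)/o_i(u_i)\big)_{i,j}.$$
Spieß's cocycles [Sp]
$$\beta_{g_i}(a)=g_i(a)1_{aO_i}+g_i\cdot(1_{O_i}-1_{aO_i})\qquad(a\in F_i^\times)$$
have a cup product $\beta_g\in H^r(F_R^\times,C_c(F_R,K))$.

Let $\Delta\cong\mathbb Z^{n-1+r}$ be the group of totally positive $R$-units. Using Shintani cones and a smoothing prime $\lambda$, Dasgupta and Spieß define $\kappa_{\chi,\lambda}\in H^{n-1}(\Delta,\mathrm{Meas}(F_R))$; we recall it in §3.5. They conjecture [DS, Conjectures 3.1 and 3.2, Remark 3.3] that
$$\mathcal R_\chi(g)=\frac{\langle\kappa_{\chi,\lambda}\cup\beta_g,[\Delta]\rangle}{\langle\kappa_{\chi,\lambda}\cup\beta_o,[\Delta]\rangle},\qquad o=(o_i).\tag{1}$$
Taking each $g_i$ to be $o_i$ or $-\log_p\circ\mathrm N_{F_i/\mathbb Q_p}$ gives all principal minors of Gross's regulator matrix, and hence its characteristic polynomial.

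**Theorem B.** *Formula (1) holds for all $r$, all $g$ and all $p$, provided that $H\not\subset F(\mu_{p^\infty})$.*

The full determinant was known by Dasgupta–Kakde–Ventullo [DKV]. The diagonal entries were known by Dasgupta–Kakde [DK] and Dasgupta–Honnor–Spieß [DHS], for $p$ odd and $H\cap F(\mu_{p^\infty})$ totally real. I know of no earlier general result for the intermediate minors.

The excluded characters are not treated here. If $H\subset F(\mu_{p^\infty})$, then $\chi$ kills the inertia group at $\mathfrak p_i$, whose index in $\mathbb Z_p^\times$ divides $e(\mathfrak p_i/p)$. So the order of $\chi$, which is even, divides every $e(\mathfrak p_i/p)$. Thus nothing is excluded when $p$ is unramified in $F$, and each $F$ has only finitely many excluded pairs $(p,\chi)$.

### 1.3 Method and credits

The idea of de Mello Bezerra [Be] is to enlarge the coefficients until the torus becomes acyclic. The polylogarithm is then determined by its residue, so it can be computed with rays and cones. He uses Laurent series and a fixed unit group, and notes that this gives no integrality. We obtain acyclicity from twisted test functions instead. This is integral and equivariant for a general linear group, and Theorem A needs both properties.

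Roset and Xu suggested that a comparison with Shintani's method might lead to their conjecture. The twists come from Cassou-Noguès [CN]. Choosing cone generators separately for each twist follows [BHYY], and extracting a cocycle from an exact complex is as in [SV].

Section 3 extends the horizontal Iwasawa theory of [Da, DK] to higher rank, using the formalism of [Sp, DS2]. Its arithmetic input is the minus part of the equivariant Tamagawa number conjecture [BBDS, DKS]. I have not been able to consult the recent preprint [Z] on a related subject.

## 2. Acyclic tori and cones

### 2.1 An exact complex

Fix a nonzero ideal $\mathfrak c\subsetneq O_F$ prime to $p$, with $\mathfrak c\cap\mathbb Z=c\mathbb Z$. We take $\mathfrak c=cO_F$ for Theorem A and $\mathfrak c=\lambda$ for Theorem B.

Let $\Lambda\subset F$ be the ring of elements integral at all primes dividing $c$. Let $\mathcal G$ be the group of $\mathbb Q$-linear automorphisms of $F$ that preserve $\Lambda$ and $\mathfrak c\Lambda$. It contains $\Lambda_+^\times$. Let $\Xi$ be the set of nontrivial additive characters $\Lambda/\mathfrak c\Lambda\to A^\times$, and put
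$$\varphi=-\sum_{\xi\in\Xi}\xi=1-\mathrm N\mathfrak c\cdot1_{\mathfrak c\Lambda}.$$

Let $\mathcal S$ be the free $A$-module of locally constant, compactly supported functions on the finite adeles of $F$ away from $c$. We view these as functions on the dense subgroup $\Lambda$; each is supported on a lattice. Let $\mathcal S^\circ$ consist of those vanishing at $0$. Put
$$\mathcal M=\bigoplus_{\xi\in\Xi}\xi\mathcal S,\qquad\mathcal M^\circ=\bigoplus_{\xi\in\Xi}\xi\mathcal S^\circ.$$
The group $\Lambda\rtimes\mathcal G$ acts on $\mathcal M$. The map $\mathcal S\to\mathcal M$ given by $f\mapsto\varphi f=(-\xi f)_\xi$ is $\mathcal G$-equivariant.

Let $W_k$ be the free $A$-module on $F^{k+1}$, viewed as affine $k$-simplices in $V$. Then $W_\bullet$ is a free $A[\Lambda]$-resolution of $A$. Put
$$\mathcal P_\bullet=\mathcal M\otimes_{A[\Lambda]}W_\bullet .$$

**Lemma 1.** *If $v\in\Lambda$ and $\xi(v)\ne1$, the operator $(D_vm)(x)=m(x+v)-m(x)$ is bijective on $\xi\mathcal S$. The complex $\mathcal P_\bullet$ is exact, including in degree $0$.*

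*Proof.* Given $m=\xi f$, choose a positive integer $\nu\equiv1\pmod c$ such that $\nu v$ is a period of $f$. Then $m(x+\nu v)=\xi(v)m(x)$. Since $p\nmid c$, the element $\xi(v)-1$ is a unit. So $D_v$ is injective, and
$$(D_v^{-1}m)(x)=(\xi(v)-1)^{-1}\sum_{0\le k<\nu}m(x+kv).\tag{2}$$
The homology of $\mathcal P_\bullet$ is $\bigoplus_\xi H_*(\Lambda,\xi\mathcal S)$. On the $\xi$-summand, such a $D_v$ acts both invertibly and as zero. ∎

Let $\overline W_\bullet$ be the quotient of $W_\bullet$ by the simplices that miss $0$. Rational affine simplices compute the homology of $V$ and of $V\setminus0$: one cones off in convex open sets, then uses barycentric subdivision and Mayer–Vietoris. So $\overline W_\bullet$ has homology $A(\mathrm{sgn})$, concentrated in degree $n$. There is an equivariant chain map
$$\rho:\mathcal P_\bullet\to\overline W_\bullet,\qquad m\otimes\mathsf s\mapsto\sum_{x\in\Lambda}m(x)(x+\mathsf s),$$
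in which only finitely many terms are nonzero.

Take a projective $A[\mathcal G]$-resolution $Z_\bullet\to\mathcal M^\circ$. By Lemma 1, $\mathcal P_{\bullet+1}$ is a resolution of $\mathcal P_0$. So the map $m\mapsto m\otimes(0)$ lifts to a chain map $h:Z_\bullet\to\mathcal P_{\bullet+1}$, uniquely up to homotopy.

Since $\rho(m\otimes(0))=0$ for $m\in\mathcal M^\circ$, the composite $\rho h$ is a chain map into the shift of the whole complex $\overline W_\bullet$. It defines an element of $\mathrm{Ext}^{n-1}_{\mathcal G}(\mathcal M^\circ,A(\mathrm{sgn}))$. Pulling back by $f\mapsto\varphi f$ gives
$$\mathrm{Eis}\in H^{n-1}\big(\mathcal G,\mathrm{Hom}(\mathcal S^\circ,A(\mathrm{sgn}))\big).$$
By the uniqueness of $h$, restrictions to subgroups and submodules can be computed from any projective resolution and any lift.

### 2.2 Comparison with cones

Put $e_1=(1,0,\dots,0)\in V$. For a rational polyhedron $B$, let $B^*$ be the set of $x$ with $x+te_1\in B$ for all small $t>0$. Let $C(v)$ be the cone spanned by $v=(v_1,\dots,v_n)$.

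**Proposition 2.** *There is a class $\mathrm{Sh}\in H^{n-1}(\Lambda_+^\times,\mathrm{Hom}(\mathcal S,A))$ with the following properties.*

*(a) On $\mathcal S^\circ$ it equals the restriction of $\mathrm{Eis}$.*

*(b) Orient $E\otimes\mathbb R$ suitably. If $f\in\mathcal S$ is $\mathbb Z$-valued and is fixed by a subgroup $E'\subset E$ of finite index, then*
$$\langle\mathrm{Sh}(f),[E']\rangle=\sum_{x\in\Lambda_+/E'}\varphi(x)f(x)\,\mathrm Nx^{-s}\Big|_{s=0}.$$

*(c) If $\mathrm N\mathfrak c$ is prime, $\mathrm{Sh}$ is represented by the homogeneous cocycle*
$$v\mapsto\Big(f\mapsto\mathrm{sgn}(v)\sum_{x\in\Lambda\cap C(v)^*}\varphi(x)f(x)\,\mathrm Nx^{-s}\Big|_{s=0}\Big).$$

*Proof.* Let $Y_\xi=\{v\in\Lambda_+:\xi(v)\neq1\}$. This set is nonempty, and $\Lambda_+^\times$ acts freely on the pairs $(\xi,v)$. Hence
$$Z_k=\bigoplus_\xi\xi\mathcal S\otimes A[Y_\xi^{k+1}],$$
with the simplicial differential, is a free $A[\Lambda_+^\times]$-resolution of $\mathcal M$. Replacing $\mathcal S$ by $\mathcal S^\circ$ resolves $\mathcal M^\circ$.

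Triangulate the parallelepiped spanned by $w_1,\dots,w_k$ as
$$\square(w)=\sum_{\pi\in S_k}\mathrm{sign}(\pi)\,(0,\ w_{\pi1},\ w_{\pi1}+w_{\pi2},\ \dots,\ w_{\pi1}+\dots+w_{\pi k}).$$
Interior faces cancel, so $\partial\square(w)=\sum_i(-1)^{i-1}\big((w_i+\square(\widehat w_i))-\square(\widehat w_i)\big)$, where $\widehat w_i$ omits $w_i$. It follows that
$$h(m\otimes(v_1,\dots,v_k))=D_{v_1}^{-1}\cdots D_{v_k}^{-1}m\otimes\square(-v_1,\dots,-v_k)$$
is an equivariant chain map lifting $m\mapsto m\otimes(0)$.

A rational hyperplane has equation $\mathrm{Tr}(ax)=b$ with $a\in F^\times$, so it meets $\mathbb Re_1$ in at most one point. Therefore the multiplicity of a chain at $-te_1$, for small $t>0$, defines a quasi-isomorphism $\deg:\overline W_\bullet\to A[n]$. It is $\Lambda_+^\times$-equivariant, since that group preserves the ray through $e_1$.

Define $\mathrm{Sh}$ to be the class of $\deg\circ\rho\circ h$, pulled back by $f\mapsto\varphi f$. This gives (a).

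The cocycle vanishes when the $v_i$ are dependent. Otherwise let $\Pi$ be the parallelepiped they span. We have $-te_1\in x-\Pi$ for all small $t$ exactly when $x\in\Pi^*$. So (2), with a common $\nu$, gives
$$\deg\rho h(m\otimes v)=\mathrm{sgn}(v)\frac{\sum_{x\in\nu\Pi^*}m(x)}{\prod_i(1-\xi(v_i))}=\mathrm{sgn}(v)\sum_{x\in C(v)^*}m(x)\,\mathrm Nx^{-s}\Big|_{s=0}.\tag{3}$$
The last equality is Shintani's formula [Sh, CN]: for roots of unity $\zeta_i\ne1$, the series $\sum_{k\in\mathbb N^n}\zeta^k\,\mathrm N(x+\sum k_i\nu v_i)^{-s}$ takes the value $\prod(1-\zeta_i)^{-1}$ at $s=0$.

If $\mathrm N\mathfrak c$ is prime, then $\Lambda_+^\times\subset Y_\xi$ for every $\xi$. So (3) gives (c).

For (b), shrinking $E'$ multiplies both sides by the index. We may thus assume that $E'$ fixes every $\xi$. Choose $v_\xi\in Y_\xi$, and map the bar resolution of $E'$ to $Z_\bullet$ by
$$(\epsilon_i)_i\mapsto-\sum_\xi\xi f\otimes(\epsilon_iv_\xi)_i.$$
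Evaluating $\epsilon\mapsto\mathrm{sgn}(\epsilon)1_{C(\epsilon)^*}$ on the standard fundamental cycle gives a signed fundamental domain: its $E'$-translates sum to $1$ on $V_+$ ([DF]; [CDG, Theorem 1.5]). This remains true after multiplying the cones by $v_\xi$. Now apply (3) and sum over $\xi$. ∎

From now on $E\otimes\mathbb R$ has the orientation of (b).

### 2.3 Comparison with torus bundles

Here we are in the setting of §1.1, with $\mathfrak c=cO_F$. Let $\phi_L$ be the characteristic function of the closure of $L$ in the finite adeles away from $cp$.

**Proposition 3.** *Restrict $\mathrm{Eis}$ to $\mathrm{SL}(L)$ and to the functions $\phi_L\otimes f$ with $f$ supported on $\mathbb X$. The result is $\pm c_*\mu_L$, where $c_*$ is pushforward by $x\mapsto cx$ and the sign depends only on $n$.*

*Proof.* Let $\Gamma\subset\mathrm{SL}(L)$ have finite index. We claim that if $z'\in H_\Gamma^{n-1}(T\setminus T[c],A)$ has the same residue as $z$ and satisfies $[c]_*z'=0$, then $z'=z$.

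Two classes with equal residues differ by an element of $H^{n-1}_\Gamma(T,A)$. This group injects into the cohomology of the complement of any finite invariant set. The operator $[a]_*$ acts on $H^i(\Gamma,H^j(T,A))$ by $a^{n-j}$. Hence both $[c]_*$ and $[p]_*-1$ are invertible on $H^{n-1}_\Gamma(T,A)$.

The first fact shows that $z'$ is unique. So it is fixed by $[a]_*$ for $a$ prime to $c$, as $[a]_*z'$ has the same two properties. The second fact then gives $z'=z$, proving the claim.

Now let $x\in L\setminus pL$ and $k\ge1$, and let $\Gamma$ be the stabilizer of $x+p^kL$. Put $T'=V/cp^kL$. The elements of $\mathcal M$ built from functions on $L/p^kL$ form the module
$$\mathcal M'=\ker\big(A[L/cp^kL]\to A[L/p^kL]\big).$$
The complex $\mathcal P'_\bullet=\mathcal M'\otimes_{A[L]}W_\bullet$ consists of the affine chains on $T'$ whose pushforward to $T'/T'[c]$ is zero. It is exact by the proof of Lemma 1, and it maps to $\mathcal P_\bullet$.

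The function $\varphi1_{cx+p^kL}$ is the invariant $0$-cycle
$$(cx+T'[c])-c^n\{cx\}\in\mathcal P'_0.$$
Lift it to a chain map $h$ from a projective $A[\Gamma]$-resolution of $A$ to $\mathcal P'_{\bullet+1}$. Then $h$ is an equivariant $1$-cycle on $T'$ relative to $cx+T'[c]$.

By equivariant Poincaré–Lefschetz duality, $h$ defines a class
$$z'\in H_\Gamma^{n-1}\big(T'\setminus(cx+T'[c]),A\big)$$
whose residue is the above $0$-cycle. Its pushforward to the quotient by $T'[c]$ is zero. Restriction to the origin corresponds under duality to passing to chains relative to $T'\setminus0$, that is, to applying $\rho$. So $0^*z'=\pm\mathrm{Eis}(1_{cx+p^kL})$.

The $\Gamma$-equivariant homeomorphism $T'\to T$ given by $v\mapsto(cx-v)/cp^k$ sends the cycle to $T[c]-c^n\{0\}$ and the origin to $x/p^k$. By the claim it identifies $z'$ with $\pm z$. Hence $\mathrm{Eis}(1_{cx+p^kL})=\pm(x/p^k)^*z$. ∎

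The construction of $z'$ with $x=0$ and $k=0$ shows that $z$ exists for every $p$. The proposition then does the same for $\mu_L$.

**Lemma 4.** *Let $\Gamma\subset\mathrm{GL}(L)$ be a congruence subgroup containing an element of determinant $-1$. Then*
$$H^{n-1}(\Gamma,\mathbb D_0(\mathrm{sgn}))\otimes\mathbb Q\to H^{n-1}(\Gamma\cap\mathrm{SL}(L),\mathbb D)\otimes\mathbb Q$$
*is injective. For $\Gamma=\mathrm{GL}(L)$ its image contains $\mu_L$.*

*Proof.* By Li–Sun [LS] (see also [BS]), the complex cohomology of a congruence subgroup of $\mathrm{SL}_n(\mathbb Z)$ agrees in degrees at most $n-2$ with the continuous cohomology of $\mathrm{SL}_n(\mathbb R)$. In these degrees the latter is generated by the Borel forms $\mathrm{tr}((X^{-1}dX)^{4k+1})$ on positive definite matrices. These forms are $\mathrm{GL}_n(\mathbb R)$-invariant, so $H^{n-2}(\Gamma,K(\mathrm{sgn}))=0$. Injectivity follows from the sequence $0\to\mathbb D_0\to\mathbb D\to A\to0$.

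By Proposition 3, $\mu_L$ extends to a class for $\mathrm{GL}(L)$ with values in $\mathbb D(\mathrm{sgn})$. So it suffices to show that the total mass $y\in H^{n-1}(\mathrm{SL}(L),A)$ of $\mu_L$ vanishes. This class is the trace of $z|_{T[p]\setminus0}$.

In the Borel construction, restrict $[p]_*z=z$ to a small sphere bundle $S$ around the zero section, with projection $\pi$. This gives $z|_S+\pi^*y=z|_S$. By the Gysin sequence $\pi^*$ is injective in degree $n-1$, so $y=0$. ∎

## 3. Periods and regulators

### 3.1 The period formula

Use the notation of §1.2, and assume that $\chi$ is unramified at the primes dividing $c$. Let $\mathbb A'$ be the finite adeles away from $c$ and $R$.

Let $\phi\in C_c^\infty(\mathbb A',A)$, and let $\Delta'\subset\Delta$ be a subgroup of finite index fixing $\phi$. Restricting $\mathrm{Sh}$ to the functions $\phi\otimes f$ gives $\mathrm{Sh}_\phi\in H^{n-1}(\Delta',\mathrm{Meas}(F_R))$. Put
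$$\mathrm{Per}(\phi,g)=[\Delta:\Delta']^{-1}\langle\mathrm{Sh}_\phi\cup\beta_g,[\Delta']\rangle.$$
This does not depend on $\Delta'$. Both $\mathrm{Sh}$ and $\beta_g$ are classes for the abelian group $\Lambda_+^\times$, so $\mathrm{Per}(\alpha\phi,g)=\mathrm{Per}(\phi,g)$ for $\alpha\in\Lambda_+^\times$.

Normalize class field theory so that uniformizers correspond to arithmetic Frobenius elements. Then $\chi$ is a character of the compact group $\mathrm{Cl}=\mathbb A'^\times/\overline{\Lambda_+^\times}$. Give $\mathrm{Cl}$ total volume $h_R$, the narrow class number of the ring of $R$-integers. Put
$$\mathrm{Per}_\chi(\phi,g)=\int_{\mathrm{Cl}}\chi(b)\,\mathrm{Per}(b^{-1}\phi,g)\,db.$$
This is a finite sum, and
$$\mathrm{Per}_\chi(b\phi,g)=\chi(b)\,\mathrm{Per}_\chi(\phi,g)\qquad(b\in\mathbb A'^\times).\tag{4}$$

**Theorem C.** *If $H\not\subset F(\mu_{p^\infty})$, then $\mathrm{Per}_\chi(\phi,g)=\mathcal R_\chi(g)\,\mathrm{Per}_\chi(\phi,o)$ for all $\phi$ and $g$.*

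Both sides are multilinear in $g$, so we may assume that each $g_i$ is $\mathbb Z_p$-valued. We compare both sides modulo $p^m$ with a Stickelberger element.

### 3.2 The analytic side

Let $S$ be a finite set of primes, disjoint from $R$ and prime to $c$, containing those ramified in $H$. Put
$$B=(A/p^m)[\varepsilon_1,\dots,\varepsilon_r]/(\varepsilon_1^2,\dots,\varepsilon_r^2),\qquad\varepsilon=\varepsilon_1\cdots\varepsilon_r.$$
A *deformation of type $(g,m,S)$* is a character $\Psi=\chi\prod_i(1+\varepsilon_i\psi_i)$ with values in $B^\times$. Here each $\psi_i$ is a continuous homomorphism from the idele class group to $\mathbb Z/p^m$ such that:

- $\psi_i$ is trivial at the infinite places and unramified outside $R\cup S$;
- $\psi_i$ equals $g_i\bmod p^m$ on $F_i^\times$, and is zero on $F_j^\times$ for $j\ne i$.

The field $M$ cut out by $\chi$ and the $\psi_i$ is CM. For a set of primes $\Sigma$ containing those ramified in $M$, and an ideal $\mathfrak d$ prime to $\Sigma$, put
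$$\theta^{\mathfrak d}_{M,\Sigma}=(1-\mathrm N\mathfrak d\cdot\sigma_{\mathfrak d}^{-1})\sum_{\sigma\in\mathrm{Gal}(M/F)}\zeta_\Sigma(\sigma,0)\,\sigma^{-1}.$$
The subscript $\Sigma$ removes the Euler factors at $\Sigma$.

Choose ideles $b_1,\dots,b_{h_R}\in\mathbb A'^\times$ whose ideals $\mathfrak b_j$ represent the narrow class group of the $R$-integers. Define functions on $\mathbb A'$ by
$$\phi_{\Psi,S}=\prod_{v\in S}\Psi_v^{-1}1_{O_v^\times}\prod_{v\notin S}1_{O_v},\qquad\Phi_\Psi=\sum_j\Psi(b_j)\,b_j^{-1}\phi_{\Psi,S},$$
and likewise for $\chi$. Unit ideles act on $\phi_{\chi,S}$ through $\chi$, so $\mathrm{Per}_\chi(\phi_{\chi,S},g)=\mathrm{Per}(\Phi_\chi,g)$. This lies in $A$, because $\Delta$ fixes $\Phi_\chi$.

We need one form of Poincaré duality. Let $\omega_i\in H^1(F_i^\times,\mathbb Z[\mathbb Z])$ be the class of the cocycle that factors through $o_i$ and sends a uniformizer to $[0]$. Put $\omega=\omega_1\cup\dots\cup\omega_r$, and orient $\Delta\otimes\mathbb R$ suitably. Then every class $\kappa$ of degree $n-1$ for $\Delta'$, with values in linear forms on $\mathbb Z[\mathbb Z^r]$, satisfies
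$$\langle\kappa\cup\omega,[\Delta']\rangle=\sum_{a\in\mathbb Z^r/o(\Delta')}\langle\kappa([a]),[\Delta'\cap E]\rangle.\tag{5}$$
To see this, write $\Delta'=(\Delta'\cap E)\times\Delta_1$, where $\Delta_1$ embeds in $\mathbb Z^r$ with finite index. Capping $\omega$ with $[\mathbb Z^r]$ gives $\pm[0]$. By transfer, capping it with $[\Delta_1]$ gives $\pm\sum_a[a]$.

The equivariant map $[k]\mapsto1_{\mathfrak p_i^{k+1}O_i}$ takes $\omega_i$ to $\beta_{o_i}$. So (5) gives
$$[\Delta:\Delta']\,\mathrm{Per}(\phi,o)=\sum_{a\in\mathbb Z^r/o(\Delta')}\Big\langle\mathrm{Sh}\Big(\phi\otimes\prod_i1_{\mathfrak p_i^{a_i+1}O_i}\Big),[\Delta'\cap E]\Big\rangle.\tag{6}$$

**Proposition 5.** *We have*
$$\mathrm{Per}_\chi(\phi_{\chi,S},o)=(1-\mathrm N\mathfrak c\,\chi(\mathfrak c))\,L_S(\chi,0).\tag{7}$$
*For a deformation $\Psi$ of type $(g,m,S)$, the element $\theta^{\mathfrak c}_{M,R\cup S}$ is $p$-integral, and*
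$$\Psi^{-1}(\theta^{\mathfrak c}_{M,R\cup S})=(-1)^r\varepsilon\,\mathrm{Per}_\chi(\phi_{\chi,S},g).\tag{8}$$

*Proof.* Apply (6) to $\Phi_\chi$, then use Proposition 2(b). The result is a sum over triples $(j,a,x)$ with $x\in\Lambda_+/E$. The ideal $\mathfrak n=x\mathfrak b_j\prod\mathfrak p_i^{-a_i-1}$ runs once over the integral ideals prime to $S$, and its weight is $\chi(\mathfrak n)(1-\mathrm N\mathfrak c\cdot1_{\mathfrak c\mid\mathfrak n})$. For fixed $(j,a)$ the ratio $\mathrm N\mathfrak n/\mathrm Nx$ is constant, so it does not affect the value at $s=0$. This proves (7).

For (8), let $N_i$ be $C_c^\infty(F_i,B)$ with the twisted action $a*f=\Psi(a)^{-1}\,af$. By the product formula, $f\mapsto\Phi_\Psi\otimes f$ is a $\Delta$-equivariant map $\bigotimes_BN_i\to\mathcal S\otimes B$. Let $\kappa$ be the pullback of $\mathrm{Sh}$ along it.

The equivariant map $[k]\mapsto\Psi^{-1}1_{\{o_i=k\}}$ takes $\omega_i$ to the $N_i$-valued cocycle
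$$y_i(a)=\Psi^{-1}\cdot(1_{O_i}-1_{aO_i}).$$
We compute $X=\langle\kappa\cup y_1\cup\dots\cup y_r,[\Delta]\rangle$ in two ways.

First, (5) gives
$$X=\sum_{a\in\mathbb Z^r/o(\Delta)}\big\langle\mathrm{Sh}(\Phi_\Psi\otimes\Psi^{-1}1_{\{o=a\}}),[E]\big\rangle.$$
The right side also makes sense for the tautological character with values in $\mathbb Z[\mathrm{Gal}(M/F)]$, and for that character Proposition 2(b) applies coefficientwise. The prime-to-$R$ part $\mathfrak n$ of $x\mathfrak b_j$ now runs once over the integral ideals prime to $R\cup S$. By the product formula its weight is $\sigma_{\mathfrak n}(1-\mathrm N\mathfrak c\cdot1_{\mathfrak c\mid\mathfrak n})$. This proves the integrality. Specializing to $\Psi$ gives $X=\Psi^{-1}(\theta^{\mathfrak c}_{M,R\cup S})$.

Second, $\Psi^{-1}=1-\varepsilon_ig_i$ on $F_i^\times$. Hence
$$y_i(a)=(1_{O_i}-a*1_{O_i})-\varepsilon_i\beta_{g_i}(a).$$
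The first term is a coboundary in $N_i$. Since $\varepsilon\Phi_\Psi=\varepsilon\Phi_\chi$, we get $X=(-1)^r\varepsilon\,\mathrm{Per}(\Phi_\chi,g)$. ∎

### 3.3 The algebraic side

Let $\mathfrak t\notin R\cup S$ be a prime of residue characteristic greater than $n+1$. Let $U$ be the torsion-free group of $(R\cup S)$-units of $H$ congruent to $1$ modulo $\mathfrak t$. Put $G=\mathrm{Gal}(H/F)$, and let $I$ be the kernel of $\mathbb Z[\mathrm{Gal}(M/F)]\to\mathbb Z[G]$. For $u\in U$ put
$$\mathrm{Ord}_i(u)=\sum_{\sigma\in G}o_i(\sigma u)\sigma^{-1},\qquad\mathrm{Rec}_i(u)=\sum_{\sigma\in G}(\mathrm{rec}_{\mathfrak p_i}(\sigma u)-1)\sigma^{-1}\in I/I^2.$$

We quote the following result. It consists of Rubin's conjecture and the Gross–Rubin–Stark congruence. Both follow from the equivariant Tamagawa number conjecture by [Bu, BKS]. They hold in our setting by [DKS, Theorem 1 and §1.1], and away from $2$ also by [BBDS].

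**Theorem 6 (quoted).** *The Rubin–Stark element $\eta\in\mathbb Q\otimes\bigwedge^r_{\mathbb Z[G]}U$ satisfies $(f_1\wedge\dots\wedge f_r)(\eta)\in\mathbb Z[G]$ for all $f_i\in\mathrm{Hom}_G(U,\mathbb Z[G])$. In the quotients where complex conjugation equals $-1$,*
$$\Big(\bigwedge_i\mathrm{Ord}_i\Big)(\eta)=\theta^{\mathfrak t}_{H,S},\qquad\Big(\bigwedge_i\mathrm{Rec}_i\Big)(\eta)\equiv\theta^{\mathfrak t}_{M,R\cup S}\pmod{I^{r+1}}.$$

Here $\mathrm{Rec}_i$ is viewed in $\mathrm{Hom}_G(U,\mathbb Z[G])\otimes\mathrm{Gal}(M/H)$, and the wedge is defined by multilinearity.

**Corollary 7.** *Suppose that no prime of $S$ splits completely in $H$. For a deformation $\Psi$ of type $(g,m,S)$,*
$$\Psi^{-1}(\theta^{\mathfrak t}_{M,R\cup S})=(-1)^r\varepsilon\cdot\mathcal R_\chi(g)(1-\mathrm N\mathfrak t\,\chi(\mathfrak t))L_S(\chi,0),\tag{9}$$
*and the coefficient of $\varepsilon$ lies in $A$.*

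*Proof.* Put $g_i^\chi(u)=\sum_\sigma\chi(\sigma)g_i(\sigma u)$. The map $\Psi^{-1}$ sends complex conjugation to $-1$ and kills $I^{r+1}$. Modulo $(\varepsilon_1,\dots,\varepsilon_r)^2$ it sends $\mathrm{Rec}_i$ to $-\varepsilon_ig_i^\chi$. So the left side of (9) is $(-1)^r\varepsilon\,(\bigwedge g_i^\chi)(\eta)$, and $(\bigwedge g_i^\chi)(\eta)\in A$.

The forms $g_i^\chi$ factor through the $\chi^{-1}$-part of $U\otimes K$. By the hypothesis on $S$, this space has basis $u_1,\dots,u_r$. Therefore
$$\Big(\bigwedge g_i^\chi\Big)(\eta)=\mathcal R_\chi(g)\Big(\bigwedge o_i^\chi\Big)(\eta)=\mathcal R_\chi(g)\,\chi^{-1}(\theta^{\mathfrak t}_{H,S}).\qquad∎$$

### 3.4 Existence of deformations

Let $S_0$ be the set of primes ramified in $H$, and let $t=n-1+r$ be the rank of $\Delta$.

**Lemma 8.** *Suppose $H\not\subset F(\mu_{p^\infty})$. There are an integer $d\ge1$ and a root of unity $\zeta\ne1$ with the following property. For every $m$ there is a set $Q$ of $t$ primes, avoiding any given finite set, such that $\chi(\mathfrak q)=\zeta$ for all $\mathfrak q\in Q$ and a deformation of type $(dg,m,S_0\cup Q)$ exists.*

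*Proof.* Put $F_\infty=F(\mu_{p^\infty})$ and $H_\infty=HF_\infty$, and fix a generator of $\mathbb Z_p(1)$. Kummer theory gives a homomorphism
$$k:\mathrm{Gal}(\overline F/F_\infty)\to\mathrm{Hom}(\Delta,\mathbb Z_p).$$
The group $H^\times$ is free modulo its finite torsion, so $\Delta\otimes\mathbb Q_p$ injects into $H^1(H,\mathbb Q_p(1))$. Also $H^1(H_\infty/H,\mathbb Q_p(1))=0$, because a central element acts by a scalar different from $1$. So $\Delta\otimes\mathbb Q_p$ injects into $H^1(H_\infty,\mathbb Q_p(1))$. This means that $k(\mathrm{Gal}(\overline F/H_\infty))$ is open.

By hypothesis some $\sigma_0$ fixing $F_\infty$ has $\zeta:=\chi(\sigma_0)\ne1$. The coset $\sigma_0\mathrm{Gal}(\overline F/H_\infty)$ has open image under $k$. So it contains $\sigma_1,\dots,\sigma_t$ with linearly independent images. Choose an integer $d_1\ge1$ and $a_{ij}\in\mathbb Z_p$ with
$$d_1g_i|_\Delta=\sum_ja_{ij}k(\sigma_j).$$

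By Chebotarev's theorem, choose distinct primes $\mathfrak q_j\nmid p$, outside the given set, with Frobenius $\sigma_j$ in $H(\mu_{p^m},\Delta^{1/p^m})$. Then $\chi(\mathfrak q_j)=\zeta$. The $p^m$-th power residue symbol is a character $k_j:O_{\mathfrak q_j}^\times\to\mathbb Z/p^m$ that agrees with $k(\sigma_j)$ on $\Delta$.

Thus $\psi_i'=d_1g_i-\sum_ja_{ij}k_j$ is a $\mathbb Z/p^m$-valued character of
$$\mathcal U=V_+\times F_R^\times\times\prod_{v\notin R}O_v^\times$$
that vanishes on $\Delta=\mathcal U\cap F^\times$. Extend it trivially across $F^\times$ to $F^\times\mathcal U$, which has index $h_R$ in the ideles. The characters $\psi_i(x)=\psi_i'(x^{2h_R})$ have the required properties, with $d=2h_Rd_1$. ∎

### 3.5 Proofs of Theorems C and B

*Proof of Theorem C.* Put $P(g)=\mathrm{Per}_\chi(\phi_{\chi,S_0},g)$, and fix $\mathfrak t\notin R\cup S_0$ as in §3.3. For each $m$, take $Q$ and $\Psi$ from Lemma 8, with $Q$ avoiding $R$, $S_0$, $\mathfrak t$ and the primes dividing $c$. Put $S=S_0\cup Q$.

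We have $\phi_{\chi,S}=\prod_{\mathfrak q\in Q}(1-\varpi_{\mathfrak q})\phi_{\chi,S_0}$, where $\varpi_{\mathfrak q}$ is a uniformizer. By (4), passing from $S_0$ to $S$ multiplies the period by $(1-\zeta)^t$. It multiplies $L(\chi,0)$ by the same factor.

Apply $\Psi^{-1}$ to the identity
$$(1-\mathrm N\mathfrak t\,\sigma_{\mathfrak t}^{-1})\,\theta^{\mathfrak c}_{M,R\cup S}=(1-\mathrm N\mathfrak c\,\sigma_{\mathfrak c}^{-1})\,\theta^{\mathfrak t}_{M,R\cup S}.$$
Using (7), (8), (9) and $\varepsilon\Psi=\varepsilon\chi$, we obtain
$$d^r(1-\zeta)^t(1-\mathrm N\mathfrak t\,\chi(\mathfrak t))\cdot\big(P(g)-\mathcal R_\chi(g)P(o)\big)\in p^mA.$$
The factor in front is nonzero and independent of $m$. Hence $P(g)=\mathcal R_\chi(g)P(o)$.

By the uniqueness theorem of Tate and Weil (see [Ku]), the linear forms on $C_c^\infty(\mathbb A',K)$ that satisfy (4) form a one-dimensional space. By (7) we have $P(o)\ne0$, so $\mathrm{Per}_\chi(\cdot,o)$ spans this space. Therefore $\mathrm{Per}_\chi(\cdot,g)$ is a multiple of it, and evaluating at $\phi_{\chi,S_0}$ shows that the multiple is $\mathcal R_\chi(g)$. ∎

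*Proof of Theorem B.* Let $S$ consist of $S_0$ and the primes above $p$ outside $R$. In [DS], $\lambda$ has prime norm $\ell$, and no prime of $R\cup S$ divides $\ell$. The class $\kappa_{\chi,\lambda}$ is represented by the cocycle sending $v\in\Delta^n$ to the measure
$$\Omega\mapsto\mathrm{sgn}(v)\sum_j\sum_x(1-\ell\cdot1_{\lambda\mid x})\,\chi(x\mathfrak b_j)\,\mathrm Nx^{-s}\Big|_{s=0}.$$
Here $x$ runs over the elements of $F\cap C(v)^*$ lying in $\Omega\subset F_R$ for which $x\mathfrak b_j$ is integral away from $R$ and prime to $S$.

(This is the standard smoothing. It gives the integrality and the factor $1-\ell\chi(\lambda)$ stated in [DS]. The displayed formula for $L_\lambda$ in §2 of the arXiv version appears to be misprinted.)

By Proposition 2(c) with $\mathfrak c=\lambda$, this class is $\mathrm{Sh}_{\Phi_\chi}$. So the right side of (1) is
$$\mathrm{Per}_\chi(\phi_{\chi,S},g)/\mathrm{Per}_\chi(\phi_{\chi,S},o).$$
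The denominator is nonzero by (7). Now apply Theorem C. ∎

## 4. Proof of Theorem A

Take $\mathfrak c=cO_F$ and $R=\{pO_F\}$, so that $\Delta=E\times p^{\mathbb Z}$. Use $\Delta'=E_L\times p^{\mathbb Z}$. By (6) and Proposition 2(b),
$$[E:E_L]\,\mathrm{Per}(\phi_L,o)=\zeta(pL,0)-c^n\zeta(cpL,0)=(1-c^n)\zeta(L,0).\tag{10}$$

The class $\mathrm{Eis}$ is not defined on $\phi_L\otimes1_{O_p}$, which is nonzero at the origin. We therefore work with differences.

**Lemma 9.** *Let $\mathfrak q$ be an invertible prime of $\mathcal O$ not dividing $cp$. Then*
$$[E:E_L]\,\mathrm{Per}(\phi_L-\phi_{\mathfrak qL},\log_p)=\pm\big(J(L)-J(\mathfrak qL)\big),$$
*with a sign independent of $L$ and $\mathfrak q$.*

*Proof.* Put $\Gamma=\mathrm{GL}(L)\cap\mathrm{GL}(\mathfrak qL)$. This is a congruence subgroup, and by elementary divisors it contains an element of determinant $-1$.

The function $\phi=\phi_L-\phi_{\mathfrak qL}$ vanishes at $0$ and is fixed by $\Gamma\times p^{\mathbb Z}\subset\mathcal G$. Restricting $\mathrm{Eis}$ to $\phi\otimes C_c^\infty(F_p,A)\subset\mathcal S^\circ$ gives
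$$\kappa\in H^{n-1}(\Gamma\times p^{\mathbb Z},\mathrm{Meas}(F_p)(\mathrm{sgn})).$$
By Proposition 2(a), its restriction to $\Delta'$ is $\mathrm{Sh}_\phi$.

The module $C_c^\infty(F_p,A)$ is free over the group ring $A[p^{\mathbb Z}]$. A basis consists of $1_{O_p}$ together with a basis of a complement to the constants in $C^\infty(\mathbb X,A)$. So $H^1(p^{\mathbb Z},\mathrm{Meas}(F_p))=0$. By Hochschild–Serre, $\kappa$ is inflated from a class of $\Gamma$ with values in $p^{\mathbb Z}$-invariant measures.

Such a measure gives mass zero to $\mathbb X=O_p\setminus pO_p$. Restricting measures to $\mathbb X$ thus produces a class $\kappa_0\in H^{n-1}(\Gamma,\mathbb D_0(\mathrm{sgn}))$. By Proposition 3 it lifts $\pm c_*(\mu_L-\mu_{\mathfrak qL})$. By Lemma 4,
$$\kappa_0=\pm c_*(\mu_{0,L}-\mu_{0,\mathfrak qL})$$
after tensoring with $\mathbb Q$.

Since $\log_pp=0$, we have $\beta_{\log_p}(p)=1_{\mathbb X}\log_p$. As $\kappa$ is inflated from $\Gamma$, evaluating on $[\Delta']=\pm[E_L]\times[p^{\mathbb Z}]$ gives
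$$\langle\kappa\cup\beta_{\log_p},[\Delta']\rangle=\pm\langle\kappa_0(\log_p),[E_L]\rangle.$$
Finally, $c_*$ changes $\log_p$ by a constant, which integrates to zero. ∎

Let $\chi$ be a totally odd character of $\mathrm{Pic}^+(\mathcal O)=\mathrm{Gal}(H_{\mathcal O}/F)$. It is unramified at the primes dividing $c$. Since $p$ is unramified in $F$, it satisfies the hypothesis of Theorem C, as explained in §1.2.

Choose $\mathfrak q$ with $\chi(\mathfrak q)\ne1$. Apply Lemma 9 to each $\mathfrak a^{-1}L$, multiply by $\chi(\mathfrak a)$, and sum over $\mathrm{Pic}^+(\mathcal O)$. After cancelling $1-\chi(\mathfrak q)$ we get
$$\sum_{\mathfrak a}\chi(\mathfrak a)J(\mathfrak a^{-1}L)=\pm[E:E_L]\sum_{\mathfrak a}\chi(\mathfrak a)\,\mathrm{Per}(\phi_{\mathfrak a^{-1}L},\log_p).$$
Up to a volume factor, the last sum is $\mathrm{Per}_\chi(\phi_L,\log_p)$. By Theorem C and (10), the right side equals
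$$\pm\mathcal R_\chi(\log_p)\sum_{\mathfrak a}\chi(\mathfrak a)\,\mathrm{ord}_p(\sigma_{\mathfrak a}u_L).$$
The element $\sum\chi(\mathfrak a)\sigma_{\mathfrak a}u_L$ lies in the one-dimensional $\chi^{-1}$-part of the $p$-units. On that line $\log_p=\mathcal R_\chi(\log_p)\,\mathrm{ord}_p$. Hence
$$\sum_{\mathfrak a}\chi(\mathfrak a)J(\mathfrak a^{-1}L)=\pm\sum_{\mathfrak a}\chi(\mathfrak a)\log_p(\sigma_{\mathfrak a}u_L).\tag{11}$$

Now suppose $\chi$ is not totally odd. The right side of (11) vanishes, because every complex conjugation inverts $u_L$.

For the left side, let $\alpha\in F^\times$ be prime to $cp$. Multiplication by $\alpha$ identifies $L$ with $\alpha L$ and commutes with $E_L$. It multiplies the orientation by $\mathrm{sign}(\mathrm N\alpha)$ and changes $\log_p$ by a constant. So $J(\alpha L)=\mathrm{sign}(\mathrm N\alpha)J(L)$. Choosing $\alpha$ with $\chi(\alpha\mathcal O)\ne\mathrm{sign}(\mathrm N\alpha)$ shows that the left side vanishes too.

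Thus (11) holds for all $\chi$, with one sign. Fourier inversion gives the formula of Theorem A.

It remains to match the normalization of [RX]. Scaling $\tau$ by a totally positive element changes neither the point of Drinfeld's domain nor $\sigma_{\mathfrak a}$, so we may take $\mathfrak a$ prime to $cp$. We have shown that
$$J_{E,\mathcal L}[\tau]=\log_p(\sigma_{\mathfrak a}u')$$
for every $\mathfrak a$, where $u'=u_{O_F}^{\pm1}$.

Let $u$ be the unit in their conjecture. By [RX, Theorem 1.5], $\mathrm{Tr}_{F_p/\mathbb Q_p}\log_p\sigma_{\mathfrak a}(u'/u)=0$ for all $\mathfrak a$. Gross's rank one regulator is nonzero [Gr, Proposition 2.13]; that is, $\mathrm{Tr}\circ\log_p$ is injective on each totally odd eigenline of the $p$-units. So $u'=u$ up to torsion, and Conjecture 1.6 of [RX] follows. ∎
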